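\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\B}{{\rm B}}
\newcommand{\Cyl}{{\rm Z}}
\newcommand{\e}{\mathsf e}
\newcommand{\id}{{\rm id}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1} (\emph{#2}).}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Optimal squeezing constants for the Hofer cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

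\begin{abstract}
For all $1\leq d<k<n$ we find the least $R$ such that every compact subset of
$\B^{2d}(1)\times\R^{2(n-d)}$ embeds symplectically into
$\B^{2k}(R)\times\R^{2(n-k)}$. The number $R^2$ is an integer or a
half-integer, and when it is an integer the whole cylinder embeds. The case
$d=1$, $k=n-1$ is a question of Hofer. There the optimal radius is $\sqrt n$,
whereas the radius obtained by Pelayo and V\~u Ng\d{o}c grows exponentially. We
also show that $\B^2(1)\times\R^{2(n-1)}$ embeds into
$\B^2(\sqrt2)^{n-1}\times\R^2$, which is optimal as well.
\end{abstract}

\maketitle

\section{Introduction}

We give $\R^{2n}=\C^n$ its standard symplectic form and write $\B^{2j}(R)$ for
the open ball of radius $R$ in $\R^{2j}$. All embeddings are symplectic, and an
embedding of a compact set means an embedding of one of its neighborhoods. We
fix $n\geq3$ and consider the cylinders
\[
\Cyl^{2d}(R):=\B^{2d}(R)\times\R^{2(n-d)},\qquad 1\leq d<n .
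\]
By Gromov's theorem \cite{Gr}, $\Cyl^{2d}(1)$ does not embed into $\Cyl^2(R)$
when $R<1$.

\subsection{Embeddings}

Hofer \cite[page 17]{Ho} asked whether $\Cyl^2(1)$ embeds into
$\Cyl^{2(n-1)}(R)$ for some $R$. Guth \cite{Gu} embedded its bounded subsets
with a uniform $R$. Pelayo and V\~u Ng\d{o}c \cite[Theorem 1.1]{PV1} embedded
the whole cylinder for $R\geq\sqrt{2^{n-1}+2^{n-2}-2}$. For the target
$\Cyl^4(R)$ the optimal radius is $\sqrt3$, by Hind and Kerman \cite{HK} and by
\cite{PV2}. For the target $\Cyl^{2k}(R)$ with $k\geq3$, Faisal \cite{Fa}
obtained the necessary condition $R^2\geq k+1$.

We determine the optimal radius for every pair of cylinders. For $1\leq d<k$
put
\[
\alpha(d,k):=
\begin{cases}
k+1&\text{if } d=1,\\
\lceil k/d\rceil&\text{if $d$ does not divide $k$},\\
k/d+1/2&\text{if $d\geq2$ and $d$ divides $k$}.
\end{cases}
\]

\begin{theorem}\label{main}
Let $1\leq d<k<n$.
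\begin{itemize}
\item[(a)] Every compact subset of $\Cyl^{2d}(1)$ embeds into $\Cyl^{2k}(R)$ if
and only if $R^2\geq\alpha(d,k)$.
\item[(b)] If $\alpha(d,k)$ is an integer, the whole of $\Cyl^{2d}(1)$ embeds
into $\Cyl^{2k}(R)$ if and only if $R^2\geq\alpha(d,k)$.
\end{itemize}
In particular, $\B^2(1)\times\R^{2(n-1)}$ embeds into
$\B^{2(n-1)}(R)\times\R^2$ if and only if $R\geq\sqrt n$.
\end{theorem}

The exponential radius in \cite{PV1} comes from iterating the case $k=2$ of the
next statement, which is \cite[Theorem 3.3]{PV1}. Each iteration loses a factor
$\sqrt2$. In fact no loss is necessary.

\begin{theorem}\label{poly}
Let $2\leq k<n$. The cylinder $\Cyl^2(1)$ embeds into
$\B^2(R_1)\times\dots\times\B^2(R_k)\times\R^{2(n-k)}$ if and only if
$R_i\geq\sqrt2$ for all $i$.
\end{theorem}

In the half-integer case we embed the whole cylinder only for
$R^2\geq k/d+1$, so the following is left open.

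\begin{question}
Suppose that $d\geq2$ divides $k>d$. Does the whole of $\Cyl^{2d}(1)$ embed
into $\Cyl^{2k}(R)$ when $R^2=k/d+1/2$?
\end{question}

\subsection{Capacities}

A \emph{generalized capacity} assigns to each $2n$-dimensional symplectic
manifold a number in $[0,\infty]$, increases under embeddings, and scales like
the symplectic form. It is shown in \cite{PV1} that none is finite on
$\Cyl^{2k}(1)$ and infinite on $\Cyl^{2(k-1)}(1)$ when $1<k<n$.
Theorem~\ref{main}(b) gives the sharp quantitative form of this fact.

\begin{corollary}
If $1\leq d<k<n$ and $\alpha(d,k)$ is an integer, every generalized capacity
$c$ satisfies $c(\Cyl^{2d}(1))\leq\alpha(d,k)\,c(\Cyl^{2k}(1))$. Equality
holds, with both sides finite and nonzero, for
$c(U)=\inf\{R^2\mid U\text{ embeds into }\Cyl^{2k}(R)\}$.
\end{corollary}

\section{Constructions and obstructions}

Theorem~\ref{main} combines the two results below. In both, $1\leq d<k<n$.

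\begin{theorem}\label{constr}
\begin{itemize}
\item[(a)] Let $n_1,\dots,n_d$ be positive integers with sum $k+1$. Then
$\{z\in\C^d\mid\sum n_a|z_a|^2<R^2\}\times\R^{2(n-d)}$ embeds into
$\Cyl^{2k}(R)$.
\item[(b)] If $d\geq2$ divides $k$ and $R^2=k/d+1/2$, every compact subset of
$\Cyl^{2d}(1)$ embeds into $\Cyl^{2k}(R)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{obstr}
Let $\ell\geq1$ and $\nu\geq2$ be integers with $d(\nu-1)=(k+1)\ell-2$. Assume
one of the following:
\[
{\rm(A)}\ \ \ell=1;\qquad
{\rm(B)}\ \ \ell=2\text{ and $d$ divides $k$};\qquad
{\rm(C)}\ \ d=1 .
\]
If every compact subset of $\Cyl^{2d}(1)$ embeds into $\Cyl^{2k}(R)$, then
$R^2\geq\nu/\ell$.
\end{theorem}

\subsection*{Idea of proof of Theorems \ref{constr} and \ref{obstr}}

Guth's Lemma \cite[Section 2]{Gu}, which builds on a map of Polterovich, wraps
a large ball around a punctured torus. The torus is then embedded together with
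the bounded factor. Our starting point is that the entire torus never has to be
embedded. It is enough to embed one \emph{dumbbell} at a time, that is, two
circles joined by an arc, provided that consecutive dumbbells match up to
isotopy. Section~\ref{sec:routes} turns this into an induction on the number of
planes to be squeezed. In Section~\ref{sec:ball} the dumbbells for the
successive planes are nested inside one another. They then share a single
reserve of area, which accounts for the $1$ in $k+1$.

Several ingredients are variants of known ones. Lemma~\ref{disp} uses the
folding of Lalonde and McDuff \cite{LM}, as do \cite{Gu,HK}. Separating the
levels of a moment map in a spare plane, as in Corollary~\ref{cor}(b), is an
idea of Hind \cite{Hi}. Lemma~\ref{slit} is close to
\cite[Lemma 3.1.5]{Sc}, and Lemma~\ref{corner} was suggested by Chekanov's tori
\cite{Ch}.

For Theorem~\ref{obstr} we count rational curves of degree $\ell$ with a local
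tangency constraint, following Cieliebak and Mohnke \cite{CM1,CM2} and McDuff
and Siegel \cite{MS}. Mikhalkin and Siegel \cite{MiS} give recursions for
closely related counts. We show directly that the counts we need are positive,
and we do not use \cite{Fa} or \cite{MiS}.

\subsection*{Proof of Theorem \ref{main}}

Choose the $n_a$ as nearly equal as possible. Theorem~\ref{constr}(a) then
embeds $\Cyl^{2d}(1)$ into $\Cyl^{2k}(R)$ for $R^2=\lceil(k+1)/d\rceil$, and
this number is $\alpha(d,k)$ whenever $\alpha(d,k)$ is an integer. The other
case is Theorem~\ref{constr}(b).

Conversely, suppose that every compact subset embeds. If $d=1$, case (C) of
Theorem~\ref{obstr} gives $R^2\geq k+1-1/\ell$ for all $\ell$. If $d\geq2$
divides $k$, case (B) with $\nu=2k/d+1$ gives $R^2\geq k/d+1/2$. Otherwise put
$\nu=\lceil k/d\rceil$ and $k'=d(\nu-1)+1$. Then $d<k'\leq k$ and
$\Cyl^{2k}(R)\subset\Cyl^{2k'}(R)$, so case (A) for $k'$ gives $R^2\geq\nu$.
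\qed

\section{Guth's Lemma for routes}\label{sec:routes}

From now on we divide the standard form by $\pi$. With
$\e(\theta)=e^{2\pi i\theta}$ and $z=\sqrt\rho\,\e(\theta)$, the form on $\C$
is $d\rho\wedge d\theta$. All embeddings are between manifolds of the same
dimension. An \emph{isotopy} of embeddings $\phi_t$ is always exact, meaning
that $\phi_t^*(\iota_{\dot\phi_t}\omega)=-dH_t$ for some functions $H_t$. Its
\emph{suspension}
\begin{equation}\label{susp}
(q,t,s)\longmapsto(\phi_t(q),\,t,\,s+H_t(q))
\end{equation}
preserves the form obtained by adding $dt\wedge ds$.

\subsection*{States and routes}

In the cylinder $T^*S^1=\R\times\R/\Z$, with the form $dp\wedge d\theta$,
consider the circle and the dumbbell
\[
C=\{p=0\},\qquad \Xi=\{p=\pm1\}\cup\{|p|\leq1,\ \theta=0\}.
\]
We identify neighborhoods of the two circles of $\Xi$ with neighborhoods of $C$
by translation in $p$. For a map $\Phi$ with a factor $\Xi$ in its domain,
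$\Phi_-$ and $\Phi_+$ denote the restrictions to these two neighborhoods. To
embed $\Xi$ into a surface it suffices to give two disjoint embeddings of $C$
and an embedded arc, otherwise disjoint from them, that leaves the first circle
along $\{\theta=0,\,p>0\}$ and reaches the second along $\{\theta=0,\,p<0\}$.
Indeed, an arc can be thickened in an area preserving way.

\begin{definition}
Let $Q$ be a compact subset of a symplectic manifold $P$, and let $M$ be a
symplectic manifold. An \emph{$m$-state over $Q$} is the germ of an embedding
$Q\times C^m\to M$. For $i\leq m$ it is also an $i$-state over
$Q\times C^{m-i}$. Every $0$-state is called \emph{recurrent}. The following
notions are defined by induction on $m$.
\begin{itemize}
\item For $m\geq1$, an \emph{$m$-step} from $\phi$ to $\phi'$ is a recurrent
$(m-1)$-state $\Phi$ over $Q\times\Xi$ with $\Phi_-=\phi$ and $\Phi_+=\phi'$.
\item An \emph{$m$-route} is a finite sequence of isotopies and of $i$-steps
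with $1\leq i\leq m$, each starting where the previous one ends. We say that it
\emph{joins} its first state to its last state.
\item For $m\geq1$, a \emph{loop} is an $m$-route from a state to itself that
contains an $m$-step. A state that has a loop is \emph{recurrent}.
\end{itemize}
\end{definition}

Steps have a direction and cannot be reversed. We regard a loop for $\Phi$ as
part of the data of the step $\Phi$. Thus a route consists in all of finitely
many embeddings and isotopies, its \emph{constituents}. It follows that a route
over $Q$ is also a route over any compact subset of a small neighborhood of
$Q$. A route may be multiplied by an identity map, and it may be precomposed
with an embedding $Q'\to Q$. It may also be postcomposed with any embedding
defined on the images of all its constituents.

\subsection*{Chains}

A \emph{chain of depth $m$} consists of the following data, for each $l\geq0$:
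compact sets $K_l$ and $O_l\subset K_l\cap K_{l+1}$ in $P$, a recurrent
$m$-state $\phi_l$ over $K_l$, and an $m$-route over $O_l$ from $\phi_l$ to
$\phi_{l+1}$.

Write the points of $P\times\C^m\times\R^2$ as $(q,z,t,s)$. An open set $U$ of
such points is \emph{carried} by the chain if there are consecutive compact
intervals $I_0,J_0,I_1,J_1,\dots$ of positive length, with union
$[t_0,\infty)$, such that the following holds on $U$:
\begin{itemize}
\item $t\geq t_0$, and $(z,s)$ is bounded when $t$ is bounded;
\item $q\in K_l$ when $t\in I_l$, and $q\in O_l$ when $t\in J_l$.
\end{itemize}

\begin{theorem}\label{chain}
An open set carried by a chain embeds into $M\times\R^2$.
\end{theorem}

\begin{proof}
If $m=0$, the routes are isotopies. Parametrize the $l$th one by $J_l$, so that
it is stationary, with $H_t=0$, near the endpoints. Use $\phi_l\times\id$ over
$I_l$ and the suspension \eqref{susp} over $J_l$. The resulting symplectic map
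preserves $t$ and is injective on each level of $t$, so it is an embedding.

Let $m\geq1$. We embed $U$ onto a set carried by a chain of depth $m-1$ in
$P\times T^*S^1$, and the theorem follows by induction.

\step{1}{The new chain}
Let $\mathcal R_l$ be the given route over $O_l$, preceded by a loop for
$\phi_l$ restricted to $O_l$. It contains an $m$-step. Form the infinite
sequence of blocks
\[
(N_0\text{ copies of a loop for }\phi_0),\ \ \mathcal R_0,\ \
(N_1\text{ copies of a loop for }\phi_1),\ \ \mathcal R_1,\ \dots,
\]
where the $N_l\geq1$ will be chosen in Step 2. Let $\Phi_0,\Phi_1,\dots$ be the
$m$-steps of this sequence, in order. Let $L_j$ be the set, $K_l$ or $O_l$,
belonging to the block of $\Phi_j$. What lies between $\Phi_j$ and $\Phi_{j+1}$
is an $(m-1)$-route over $(L_j\cap L_{j+1})\times C$.

Place $\Phi_j$ on the translate of $\Xi$ whose circles are $p=2j\pm1$. For
$0<\delta_j<1/4$ and $\delta_j'=\min(\delta_j,\delta_{j+1})$ put
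\begin{align*}
K_j'&=L_j\times\big(\{\,\big||p-2j|-1\big|\leq\delta_j\}\cup
\{|p-2j|\leq1,\ |\theta|\leq\delta_j\}\big),\\
O_j'&=(L_j\cap L_{j+1})\times\{|p-2j-1|\leq\delta_j'\}.
\end{align*}
For small $\delta_j$, the states $\Phi_j$ and the routes between them form a
chain of depth $m-1$ with these sets. A block only repeats finitely many
constituents. Hence we can take $\delta_j$ to depend only on the block of
$\Phi_j$, and not on the numbers $N_l$.

\step{2}{Stretching the last plane}
Let $\Pi_j=\{p\mid|p-2j|\leq5/4\}$. We choose the $N_l$ and an increasing
diffeomorphism $\tau$ of $\R$, with $\tau(0)=t_0$, so that on $U$
\begin{equation}\label{thin}
t=\tau(p),\ p\in\Pi_j\quad\Longrightarrow\quad
q\in L_j\ \text{ and }\ |s|\,\tau'(p)<\delta_j .
\end{equation}
First let $\tau$ send the finitely many $\Pi_j$ of the block $\mathcal R_l$
into the interior of $J_l$, with very small slope. The gap left between the
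images for $\mathcal R_{l-1}$ and $\mathcal R_l$ lies in
$J_{l-1}\cup I_l\cup J_l$, where $q\in K_l$ and $s$ is bounded. If $N_l$ is
large, $\tau$ can cover this gap with as small a slope as we wish. This gives
\eqref{thin}.

The map $(t,s)\mapsto(p,\theta)=(\tau^{-1}(t),\,s\,\tau'(\tau^{-1}(t)))$ is
symplectic. By \eqref{thin} it embeds $U$ into $P\times\C^m\times T^*S^1$, with
$p\geq0$.

\step{3}{Separating the dumbbells}
Let $(u,v)$ be Darboux coordinates on the last factor of $\C^m$. Choose $r_j$
such that $|u|<r_j$ on the part of $U$ where $p\in\Pi_j$. Choose
$G_0<G_1<\cdots$, tending to infinity, such that the intervals
$I_j'=[G_j-r_j,G_j+r_j]$ are disjoint. Let $J_j'$ be the closed interval
between $I'_j$ and $I'_{j+1}$.

Call $\{|p-2j-1|\leq\delta_j'\}$ the $j$th \emph{wall}. Let $G(p)$ be smooth
and nondecreasing, equal to $G_j$ between the walls $j-1$ and $j$, and equal to
$G_0$ before the wall $0$. Apply the symplectomorphism
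\[
(p,\theta,u,v)\longmapsto(p,\ \theta-G'(p)v,\ u+G(p),\ v)
\]
of $T^*S^1\times\R^2$, and take $(u+G(p),v)$ as the new $(t,s)$.

A point between the walls $j-1$ and $j$ keeps its $\theta$, and its new $t$ is
interior to $I_j'$. For a point of the $j$th wall, the new $t$ is interior to
$I_j'\cup J_j'\cup I_{j+1}'$. Together with \eqref{thin}, this shows that
$(q,p,\theta)\in K_j'$ when the new $t$ is in $I_j'$, and
$(q,p,\theta)\in O_j'$ when it is in $J_j'$. The other coordinates are bounded
when the new $t$ is, because $p$ is then bounded. So the image of $U$ is
carried by the new chain.
\end{proof}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] Let $F\subset\C^d$ be an open ellipsoid, exhausted by compact
ellipsoids $K_0\subset K_1\subset\cdots$. Suppose that $\phi_l$ is a recurrent
$m$-state over $K_l$ and is joined to $\phi_{l+1}$ over $K_l$. Then
$F\times\C^{m+1}$ embeds into $M\times\C$.
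\item[(b)] Let $K\subset\C^d$ be a closed ball centered at $0$, let
$G=|z_2|^2-|z_1|^2$, and let $\delta>0$. Suppose that an $m$-state over $K$ is
recurrent over $K\cap\{G\leq\delta\}$ and also over $K\cap\{G\geq-\delta\}$.
Then ${\rm int}\,K\times\B^{2m+2}(T)$ embeds into $M\times\C$ for all $T$.
\end{itemize}
\end{corollary}

\begin{proof}
If $G$ is a function with a complete flow, the suspension of that flow, with
the roles of $t$ and $s$ exchanged, is a symplectomorphism of the form
$(x,t,s)\mapsto(\psi^s(x),\,t+G(x),\,s)$. Here $\psi^s$ preserves $G$.

(a) Identify the last $\C$ with $(0,\infty)\times(0,1)$, and apply this map to
a smooth proper function $G\colon F\times\C^m\to[0,\infty)$. On the image,
$G\leq t$. After passing to a subsequence we have
$\{G\leq2l+2\}\subset K_l\times\C^m$. The image is then carried by the chain,
with $O_l=K_l$, $I_l=[2l,2l+1]$ and $J_l=[2l+1,2l+2]$.

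(b) Apply the map to $\lambda G$, where $\lambda\delta>T+1$. On the image,
$G\leq\delta$ when $t\leq1$, and $G\geq-\delta$ when $t\geq-1$. Take
$K_0=K\cap\{G\leq\delta\}$, $K_l=K\cap\{G\geq-\delta\}$ for $l\geq1$,
$O_l=K_l\cap K_{l+1}$ and $J_0=[-1,1]$. All the routes are empty.
\end{proof}

\section{Embeddings into $\B^2(\sqrt2)^k\times\R^{2(n-k)}$}

Write $D(y)=\B^2(\sqrt y)$ for the disk of area $y$. Its boundary has the
outward and inward parametrizations
\[
A^\pm_y\colon C\to\C,\qquad A_y^\pm(p,\theta)=\sqrt{y\pm p}\;\e(\pm\theta).
\]
The \emph{displacement energy} of a compact set is the infimum of
$\int_0^1(\max H_t-\min H_t)\,dt$ over the compactly supported Hamiltonians
whose time one map moves the set off itself. For $y<1$, the closure of $D(y)$
has displacement energy at most $y$ in $D(2)$.

\begin{lemma}\label{disp}
Let $K$ be a compact subset of a symplectic manifold $N$, with displacement
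energy less than $\kappa<1$. Consider the $m$-states
\[
\id_K\times A^{\pm}_{y_1}\times\dots\times A^{\pm}_{y_m}\colon
K\times C^m\to N\times D(2)^m,\qquad y_i\in(\kappa,1),
\]
with arbitrary signs. Each of them is joined to each of them by a route, which
contains an $m$-step if $m\geq1$. In particular they are recurrent.
\end{lemma}

\begin{proof}
The case $m=0$ is trivial, and we use induction. The product of $K$ with a
compact subset of $D(2)$ has displacement energy less than $\kappa$ in
$N\times D(2)$. So the last $m-1$ signs and areas can be changed at will. It
remains to change the first factor from $A^+_y$ to $A^-_{y'}$ and from $A^-_y$
to $A^+_{y'}$, for all $y,y'\in(\kappa,1)$.

\step{1}{From outward to inward}
Move $A^+_y$ and $A^-_{y'}$ by Hamiltonian isotopies of $D(2)$ until they bound
disjoint disks, and join them by an arc outside these disks. This embeds
$K\times\Xi$ into $N\times D(2)$, with displacement energy less than $\kappa$.
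By induction, its product with the last $m-1$ factors is recurrent. It is
therefore an $m$-step, and its ends are isotopic to the required states.

\step{2}{From inward to outward}
Choose an isotopy $\psi_t$ of $N$ with $\psi_0=\id$ and
$\psi_1(K)\cap K=\emptyset$. After reparametrizing it and adding functions of
$t$ to its Hamiltonian, we may assume that $0\leq H_t<\kappa$ and that $H_t=0$
near $t=0,1$. Embed the rectangle $[0,1]\times[0,\kappa]$ into
$D(\min(y,y'))$. Prolong its bottom side by two arcs which avoid the rest of
the rectangle: one inside $D(y)$ from $A^-_y$ to $(0,0)$, and one inside
$D(y')$ from $(1,0)$ to $A^+_{y'}$.

Map $K\times\Xi$ into $N\times D(2)$ as follows. The first circle and arc carry
the fiber $\id_K$. The bottom side carries the suspension \eqref{susp} of
$\psi_t$, which stays over the rectangle. The second arc and circle carry the
fiber $\psi_1|_K$. This map is injective because $\psi_1(K)\cap K=\emptyset$.

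Its image lies over the closure of $D(\max(y,y'))$, so it has displacement
energy less than some $\kappa'<1$. If we take $y_2,\dots,y_m>\kappa'$, the
induction hypothesis again gives an $m$-step whose ends are isotopic to the
required states.
\end{proof}

\subsection*{Proof of Theorem \ref{poly}}

Hind and Kerman \cite[Theorem 1.5]{HK} proved that, if $R_1<\sqrt2$ and
$R_2\geq R_1$, then $\B^2(1)\times\B^{2(n-1)}(T)$ does not embed into
$\B^2(R_1)\times\B^2(R_2)\times\R^{2(n-2)}$ for large $T$. This gives the
necessity.

For the converse let $N=D(2)$ and $m=k-1$. Choose $c_l<\kappa_l<y_l<1$, with
$c_l$ and $y_l$ increasing to $1$. Let $K_l$ be the closure of $D(c_l)$ and
$\phi_l=\id\times(A^+_{y_l})^m$. Lemma~\ref{disp} and Corollary~\ref{cor}(a)
embed $D(1)\times\C^k$ into $D(2)^k\times\C$. Multiply by $\C^{n-k-1}$. \qed

\section{Embeddings into $\B^{2k}(R)\times\R^{2(n-k)}$}\label{sec:ball}

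\subsection*{Standard states}

On $\C^r$ write $\rho_a=|z_a|^2$. Let $\mu$ be a function on a symplectic
manifold $N$ that generates an action $U_\mu^\theta$ of $\R/\Z$. The sign is
fixed so that $U^\theta_{\rho_a}$ multiplies $z_a$ by $\e(\theta)$. The
\emph{insertion} of $\mu$ into a further complex coordinate $w$ is
\[
I_w[\mu]\big(q,\sqrt x\,\e(\theta)\big)
=\big(U_\mu^{-\theta}q,\ \sqrt{x+\mu(q)}\,\e(\theta)\big).
\]
It is an embedding of $\{x>0,\ x+\mu>0\}\subset N\times\C$, and it has three
evident properties.
\begin{itemize}
\item $I_w[\mu]\circ I_w[\mu']=I_w[\mu+\mu']$ if the two actions commute.
\item $I_w[\mu]\circ S=S\circ I_w[\mu\circ S]$ if $S$ is an embedding into $N$
with invariant image.
\item On a set where $\theta$ has a real branch, the maps $I_w[t\mu]$,
$0\leq t\leq1$, form an isotopy, with Hamiltonian $\pm\mu\theta$.
\end{itemize}
Here and below we omit identity factors from compositions.

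For $a\leq r$ and $y>0$ define
\[
W^\pm_{a,y}=I_w[\rho_a]\circ(\id\times A^\pm_y)\colon\ \C^r\times C\to\C^{r+1}.
\]
This map preserves $\rho_1,\dots,\rho_r$, and the new coordinate satisfies
$|w|^2=\rho_a+y\pm p$. A \emph{standard $m$-state} is a composition
\[
S=W^{\pm}_{g_m,y_m}\circ\dots\circ W^{\pm}_{g_1,y_1}\colon\
\C^r\times C^m\to\C^{r+m},
\]
with \emph{labels} $g=(g_1,\dots,g_m)\in\{1,\dots,r\}^m$, \emph{offsets}
$y_i>0$ and arbitrary signs. With $u_i=y_i\pm p_i$ we have
\begin{equation}\label{size}
|S|^2=|z|^2+\sum_i(\rho_{g_i}+u_i).
\end{equation}
If the index $b\leq r$ is not a label, the \emph{twisted state} is
$S^{(b)}=S\circ I_{z_b}[-\sum_iu_i]$. It is defined where $\rho_b>\sum_iu_i$.

\subsection*{Key lemmas}

In the next three lemmas $L,\epsilon>0$ are given, and $\mathbb D\subset\C$ is
the closed disk of radius $L$ about $0$. We drop the label $a=1$ from
$W^\pm_{a,y}$.

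\begin{lemma}\label{slit}
There is an isotopy $\sigma_t\colon\mathbb D\to\C$, starting at the inclusion,
such that $|\sigma_t(\zeta)|^2\leq|\zeta|^2+\epsilon$ and $\sigma_1(\mathbb D)$
misses the ray $[0,\infty)$.
\end{lemma}

\begin{proof}
Write $\zeta=u+iv$ and put
\[
\psi(u)=\tfrac12\big(\sqrt{u^2+\kappa^2}-u\big),\qquad
H=\frac{\epsilon v}{2\sqrt{v^2+\psi(u)^2}},
\]
where $0<\kappa<\epsilon/L$. Let $\sigma_t$ be the flow of $\dot u=-H_v$,
$\dot v=H_u$. Since $-u\leq\psi$ and $-\psi'\leq1$,
\[
\frac{d}{dt}|\zeta|^2
=\epsilon\,\frac{-u\psi^2-v^2\psi\psi'}{(v^2+\psi^2)^{3/2}}
\leq\epsilon\,\frac{\psi}{\sqrt{v^2+\psi^2}}\leq\epsilon .
\]
The real axis is invariant, and on it $\dot u=-\epsilon/(2\psi)<0$. For
$u\geq0$ we have $\psi\leq\kappa/2$, hence $\dot u<-L$. So at time $1$ every
real point of $\mathbb D$ has $u<0$.
\end{proof}

Let $\tau$ be the map that exchanges the two coordinates of $\C^2$.

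\begin{lemma}\label{corner}
For all small $y,y'>0$ there is an embedding
$\Gamma\colon\mathbb D\times\Xi\to\C^2$ such that $\Gamma_-$ is isotopic to
$W^-_y$ and $\tau\Gamma_+$ is isotopic to $W^+_{y'}$. For $\Gamma$, and along
both isotopies, each coordinate of the image of $(\zeta,\cdot)$ has squared
modulus at most $|\zeta|^2+2\epsilon$.
\end{lemma}

\begin{proof}
Write $\sigma_1(\zeta)=\sqrt x\,\e(\varphi)$ with $0<\varphi<1$. Let
$0<\eta<\epsilon$ be less than the minimum of $x$ on $\mathbb D$. For
$|u|<\eta$ and $\vartheta\in\R/\Z$ put
\[
\Gamma_0(\zeta,u,\vartheta)=
\Big(\sqrt{x-u/2}\;\e(\varphi/2-\vartheta),\ \
\sqrt{x+u/2}\;\e(\varphi/2+\vartheta)\Big).
\]
This map is symplectic for the form $du\wedge d\vartheta$. It is injective,
because the sum of the two arguments determines $\varphi$. Moreover
$\tau\Gamma_0(\zeta,u,\vartheta)=\Gamma_0(\zeta,-u,-\vartheta)$.

For $y,y'<\eta$, embed $\Xi$ into the $(u,\vartheta)$-cylinder by joining the
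circles $(y-p,-\theta)$ and $(-y'-p,-\theta)$ with a segment. Let $\Gamma$ be
the composition with $\Gamma_0$.

For $u>0$ put
$W(\zeta,u,\vartheta)=(\zeta\e(-\vartheta),\sqrt{|\zeta|^2+u}\,\e(\vartheta))$.
It remains to deform $\Gamma_0$ into $W$ on $\{0<u<\eta\}$. The isotopy
\[
W\big(\sqrt{x-tu/2}\;\e(\varphi),\ u,\ \vartheta+t\varphi/2\big)
\]
has Hamiltonian $\pm u\varphi/2$. It equals $\Gamma_0$ at $t=1$ and
$W(\sigma_1(\zeta),u,\vartheta)$ at $t=0$. Continue with
$W(\sigma_t(\zeta),u,\vartheta)$. The bounds follow from Lemma~\ref{slit}.
\end{proof}

\begin{lemma}\label{bell}
For all small $y,y'>0$ there is an embedding
$\Delta\colon\mathbb D\times\Xi\to\C^2$, $(\zeta,\xi)\mapsto(\zeta',w)$, such
that:
\begin{itemize}
\item[(i)] $|\zeta'|=|\zeta|$ and $y'\leq|w|^2\leq|\zeta|^2+\epsilon$;
\item[(ii)] $\Delta_+=\id\times A^-_{y'}$;
\item[(iii)] $w\notin(-\infty,0]$ on the image of $\Delta_-$, and $\Delta_-$ is
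isotopic to $W_y^+$ through maps with $|\zeta'|=|\zeta|$ and
$|w|^2\leq|\zeta|^2+\epsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta L^2<\epsilon/2$. Choose $\chi\colon\R/\Z\to[0,1+\delta]$ with
integral $1$ and vanishing near $0$, and put $X(\theta)=\int_0^\theta\chi$. The
map
\[
N_\chi\big(\zeta,\sqrt x\,\e(\theta)\big)=
\big(\zeta\,\e(-X(\theta)),\ \sqrt{x+|\zeta|^2\chi(\theta)}\;\e(\theta)\big)
\]
is an embedding of $\C\times\C^*$. It is the identity over a sector around the
positive real axis, and it preserves $\theta$.

Choose a small $c>0$. Then choose $\eta$ so small that the closed disk of
radius $\sqrt\eta$ about $c$ lies in this sector and misses the closed disk of
the same radius about $0$. For $y,y'<\eta$, embed $\Xi$ into $\C^*$ by joining
the circles $A_y^+$ and $c-A^-_{y'}$ along the real axis. Multiply by the
identity of $\mathbb D$, apply $N_\chi$, and then apply $w\mapsto c-w$. This
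defines $\Delta$.

Properties (i) and (ii) hold when $c$ and $\eta$ are small, and $\Delta_-$
avoids the stated ray. For the isotopy, undo the last map through
$w\mapsto\e(t/2)(w-tc)$. Then deform $\chi$ linearly to the constant $1$, which
has Hamiltonian $\pm|\zeta|^2(\theta-X(\theta))$. Finally note that
$N_1\circ(\id\times A_y^+)=W_y^+$.
\end{proof}

\subsection*{Routes between standard states}

A route over $Q\subset\C^r$ with values in $\C^{r+m}$ lies \emph{below} a
function $f$ if every constituent sends points over $z\in Q$ to points of
squared norm less than $f(z)$. For labels $g,g'$ and an index $h\leq r$, called
the \emph{spare} index, put
\[
f_{g,g',h}=|z|^2+\rho_h+\sum_{i=1}^m\max(\rho_{g_i},\rho_{g_i'}),
\qquad f_{g,h}=f_{g,g,h}.
\]

\begin{proposition}\label{key}
Let $m\geq0$, let $Q\subset\C^r$ be a closed ball centered at $0$, and let
$\epsilon,\beta>0$. There is $\eta>0$ such that the following holds for all
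standard $m$-states $S,S'$ with offsets less than $\eta$, with labels $g,g'$,
and for all $h\leq r$.
\begin{itemize}
\item[(a)] Over $Q$, the state $S$ is joined to $S'$ by a route below
$f_{g,g',h}+\epsilon$, which contains an $m$-step if $m\geq1$.
\item[(b)] Suppose that $g=g'$, that all signs of $S$ are negative, and that
$b\notin\{g_1,\dots,g_m,h\}$. Then, over $Q\cap\{\rho_b\geq\beta\}$, the state
$S^{(b)}$ is joined to $S'$ by a route below $f_{g,h}+\epsilon$.
\end{itemize}
\end{proposition}

\begin{proof}
For $m=0$ both statements are trivial. Let $m\geq1$ and assume both for $m-1$,
for all $r$. It is enough to prove the bounds with $O(\epsilon)$ in place of
$\epsilon$, where the constant depends only on $m$. We may assume that
$2\epsilon<\beta$ and $\eta<\epsilon$. We take $\eta$ small enough for
Lemmas~\ref{corner} and \ref{bell}, with $L$ the radius of $Q$. We also take it
small enough for the induction hypothesis, with the parameters $\epsilon$ and
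$\beta/2$, over a fixed large ball in $\C^{r+1}$.

We write $S_\gamma$ for a standard $(m-1)$-state with labels $\gamma$. Let $E$
be an embedding of a compact set into $\C^{r+1}$. By induction $S_\gamma E$ is
recurrent, and its offsets and signs can be changed by routes. These routes and
loops lie below $f_{\gamma,h}\circ E+\epsilon$, for any spare index $h$ that we
like. We use this freedom without comment. In particular, for
$E=W^\pm_{a,y}$ it lets us pass from the given offsets of $S_\gamma$ to offsets
that are as small as required, depending on $y$ and $y'$, and back again.

In Steps 1 and 2 we fix $a,h\leq r$, labels $\gamma\in\{1,\dots,r\}^{m-1}$ and
$y,y'<\eta$. The maps $\Gamma$, $\Delta$ and $\tau$ act on $z_a$ and on the new
coordinate $w=z_{r+1}$. We put
\[
F=|z|^2+\rho_h+\sum_i\rho_{\gamma_i}.
\]

\step{1}{A route from $S_\gamma W^-_{a,y}$ to $S_\gamma W^+_{a,y'}$ below
$F+\rho_a+O(\epsilon)$}
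By Lemma~\ref{corner}, we have $f_{\gamma,h}\circ\Gamma\leq
F+\rho_a+O(\epsilon)$, and the same holds along the isotopies of that lemma. So
$S_\gamma\Gamma$ is an $m$-step within the required bound, and
$S_\gamma W^-_{a,y}$ is isotopic to its first end.

Let $\gamma'$ be obtained from $\gamma$ by replacing each label $a$ by $r+1$.
On the image of $\Gamma_+$, both $|z_a|^2$ and $|w|^2$ exceed the original
$\rho_a$ by at most $2\epsilon$. So part (a) for $m-1$ joins $S_\gamma\Gamma_+$
to
\[
S_{\gamma'}\Gamma_+=\tau\,S_\gamma\,\tau\Gamma_+
\]
within the bound. The outer $\tau$ is isotopic to the identity in ${\rm U}(2)$,
and this isotopy preserves norms. Finally, $S_\gamma\tau\Gamma_+$ is isotopic
to $S_\gamma W^+_{a,y'}$.

\step{2}{A route from $S_\gamma W^+_{a,y}$ to $S_\gamma W^-_{h,y'}$ below
$F+\rho_a+O(\epsilon)$}
Give $S_\gamma$ negative signs, and offsets so small that their sum is less
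than $y'$. By induction we may also assume that $S_\gamma$, as a state over
$Q\subset\C^r$, has a loop below $F+y'/2$. (For $m=1$ it is the identity, and
no loop is needed.)

The function $F$ generates a circle action that preserves $Q$. Let $\mathsf r$
be the squared norm on $\C^{r+m-1}$, which also generates a circle action. For
$T$ equal to $S_\gamma$ or to a constituent of its loop, put
\[
\mathcal H(T)=I_w[-\mathsf r]\circ T\circ I_w[F]\circ\Delta .
\]
Here $T$ acts as the identity on $w$. By Lemma~\ref{bell}(i), the maps $\Delta$
and $I_w[F]$ preserve $\rho_1,\dots,\rho_r$, and after $I_w[F]$ we have
$|w|^2\geq F+y'>\mathsf r\circ T$. So $\mathcal H(T)$ is a well defined
embedding.

The last insertion removes from $|w|^2$ exactly the squared norm of the other
coordinates. Hence
\begin{equation}\label{hopf}
|\mathcal H(T)|^2=F+|w\circ\Delta|^2\leq F+\rho_a+\epsilon .
\end{equation}
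Thus $\mathcal H$ turns the loop for $S_\gamma$ into a loop for
$\Phi=\mathcal H(S_\gamma)$, and $\Phi$ is an $m$-step within the required
bound. By \eqref{size} and the properties of insertions,
\[
\Phi=S_\gamma\circ I_w[\mu]\circ\Delta,\qquad \mu=\rho_h-\sum_iu_i .
\]

On the image of $\Delta_-$ the argument of $w$ has a real branch, and
$|w|^2+t\mu>0$ for $0\leq t\leq1$. So $S_\gamma I_w[t\mu]\Delta_-$ is an
isotopy from $S_\gamma\Delta_-$ to $\Phi_-$. By \eqref{size} it lies below
$F+\rho_a+O(\epsilon)$. By Lemma~\ref{bell}(iii), $S_\gamma W^+_{a,y}$ is
isotopic to $S_\gamma\Delta_-$ within the same bound.

At the other end, Lemma~\ref{bell}(ii) gives
\[
\Phi_+=S_\gamma\circ I_w\Big[-\sum_iu_i\Big]\circ W^-_{h,y'}
=S_\gamma^{(r+1)}W^-_{h,y'} .
\]
Apply part (b) for $m-1$ with $b=r+1$, with $y'$ in place of $\beta$, and with
the spare index $a$. This is allowed if the offsets of $S_\gamma$ were chosen
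small enough. It joins $\Phi_+$ to $S_\gamma W^-_{h,y'}$ below
$f_{\gamma,a}\circ W^-_{h,y'}+\epsilon=F+\rho_a+y'+\epsilon$.

\step{3}{Proof of {\rm(a)}}
Write $S=S_\gamma W^\pm_{g_1,y_1}$. By induction we can first replace $\gamma$
by $(g_2',\dots,g_m')$. Then we change the first factor as follows:
\[
W^-_{g_1}\longrightarrow W^+_{g_1}\longrightarrow W^-_h\longrightarrow
W^+_h\longrightarrow W^-_{g_1'}\longrightarrow W^+_{g_1'} .
\]
The arrows come alternately from Step 1 and Step 2, with the pairs of indices
$(g_1,h)$, $(g_1,h)$, $(h,g_1)$, $(h,g_1')$, $(g_1',h)$ in the role of $(a,h)$.
The first and last arrows are omitted if the signs of $S$ and $S'$ make them
unnecessary. The offsets at the two ends can be prescribed. The whole route
lies below $f_{g,g',h}+O(\epsilon)$.

\step{4}{Proof of {\rm(b)}}
Let $a=g_1$ and $\gamma=(g_2,\dots,g_m)$. For $E$ equal to $\Gamma$ or to one
of the maps in the isotopies of Lemma~\ref{corner}, put
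\[
\widetilde E=I_{z_b}[-|w|^2]\circ E\circ I_{z_b}[\rho_a],\qquad
\widehat E=I_{z_b}[-|z_a|^2]\circ E\circ I_{z_b}[\rho_a].
\]
These are defined on $\{\rho_b\geq\beta\}$, because $2\epsilon<\beta$. Their
squared norm is at most $|z|^2+\rho_a+2\epsilon$. They have the same effect as
$E$ on the moduli of all coordinates other than $z_b$. Since $b$ is neither a
label nor the spare index, they satisfy the bounds used in Step 1. From the
definitions,
\[
S^{(b)}=S_\gamma^{(b)}\,\widetilde{W^-_{a,y_1}},\qquad
\tau\,\widetilde\Gamma_+=\widehat{\tau\Gamma_+},\qquad
\widehat{W^+_{a,y'}}=W^+_{a,y'} .
\]
On the image of $\widetilde{W^-_{a,y_1}}$ we have $\rho_b\geq\beta/2$. So part
(b) for $m-1$ joins $S^{(b)}$ to $S_\gamma\widetilde{W^-_{a,y_1}}$.

Now repeat Step 1 with $\widetilde\Gamma$ in place of $\Gamma$. Use the maps
$\widetilde E$ along the first isotopy of Lemma~\ref{corner}, and the maps
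$\widehat E$ along the second. We arrive at the standard state
$S_\gamma W^+_{a,y'}$, which is joined to $S'$ by (a). All these routes lie
below $f_{g,h}+O(\epsilon)$.
\end{proof}

\subsection*{Proof of Theorem \ref{constr}}

It suffices to treat $n=k+1$. Let $r=d$, $m=k-d$ and $M=\B^{2k}(R)$.

(a) Since $k+1>d$, some $n_h$ is at least $2$. Use $h$ as a label $n_h-2$
times, and every other index $a$ as a label $n_a-1$ times. This gives $m$
labels $g$, with $f_{g,h}=\sum n_a\rho_a$. Let
$K_l=\{f_{g,h}\leq R^2-2\epsilon_l\}$, where $\epsilon_l$ decreases to $0$. Let
$\eta_l$ be given by Proposition~\ref{key} for $\epsilon_l$, and take the
sequence $\eta_l$ decreasing. Let $\phi_l$ be a standard state with labels $g$
and offsets less than $\eta_l$.

By Proposition~\ref{key}(a), $\phi_l$ is recurrent over $K_l$ and is joined to
$\phi_{l+1}$ over $K_l$, by routes with values in $M$. Apply
Corollary~\ref{cor}(a).

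(b) Let $K\subset\C^d$ be the closed ball of radius $c<1$. Use every index
$k/d-1$ times as a label, so that $f_{g,h}=(k/d)|z|^2+\rho_h$. Let
$0<\delta<1-c^2$.

On $K\cap\{\rho_2-\rho_1\leq\delta\}$ we have $\rho_2\leq(c^2+\delta)/2<1/2$,
hence $f_{g,2}<R^2$. Likewise $f_{g,1}<R^2$ on
$K\cap\{\rho_2-\rho_1\geq-\delta\}$. A standard state does not depend on the
spare index. So, by Proposition~\ref{key}(a), a single standard state with
small offsets is recurrent in $M$ over both sets. Apply
Corollary~\ref{cor}(b). \qed

\section{Proof of Theorem \ref{obstr}}

Let $X=\CP^k\times\mathbb T^{2(n-k)}$, where lines have area $R^2$ and the
torus is so large that a given compact subset of $\Cyl^{2k}(R)$ embeds into
$X$. The \emph{degree} of a sphere in $X$ is the degree of its projection to
$\CP^k$.

We consider triples $(J,p,f)$, where $J$ is a tame almost complex structure
that is integrable near $p\in X$, and $f\colon(X,p)\to(\C^d,0)$ is the germ of
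a holomorphic submersion. For a $J$-holomorphic sphere $u$ with $u(0)=p$, let
$\ord u$ be the least order of vanishing at $0$ of the components of
$f\circ u$. Let $\mathcal M(\ell',\nu')$ be the space of simple spheres of
degree $\ell'$ with $u(0)=p$ and $\ord u\geq\nu'$, modulo reparametrizations
fixing $0$.

We use the following transversality result; see \cite[Section 6]{CM1} and
\cite[Section 2.2]{MS}. Fix a closed neighborhood of $p$ that contains no
nonconstant sphere. The holomorphic jets at the marked point can be made
transverse to any given constraint by perturbing $J$ outside this neighborhood.
So for generic $J$ the space $\mathcal M(\ell',\nu')$ is an oriented manifold
of real dimension
\begin{equation}\label{dim}
2\big((k+1)\ell'-2-d(\nu'-1)\big).
\end{equation}
For a generic path between regular triples, the parametrized space is an
oriented cobordism of dimension one higher. If $J$ is integrable, regular
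isolated points count with the sign $+1$.

By assumption, \eqref{dim} vanishes for $(\ell,\nu)$. Call a triple \emph{good}
if $\mathcal M(\ell',\nu')$ is empty whenever $\ell'<\ell$ and \eqref{dim} is
negative. Generic triples are good. So are all the members of a generic path
between good triples, because \eqref{dim} is even.

\step{1}{Compactness}
We show that $\mathcal M(\ell,\nu)$ is compact over any compact family of good
triples. Consider a stable limit that is not a simple sphere of degree $\ell$.
This cannot occur in case (A).

Let $u_1,\dots,u_j$ be the nonconstant components that carry the marked point
or are attached to the tree of constant components carrying it. Measure their
orders at the marked point or at these nodes. Each $u_i$ is an $m_i$-fold cover
of a simple sphere $v_i$ of degree $\ell_i<\ell$. We have
$\sum m_i\ell_i\leq\ell$ and $\ord u_i\leq m_i\ord v_i$.

Let $f_0$ be a generic linear combination of the components of $f$, and take
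small circles on the $u_i$ around the chosen points. For spheres close to the
limit, the corresponding circles bound a region that contains the marked point
and is mapped close to $p$. By the argument principle, $f_0$ has
$\sum\ord u_i$ zeros in that region. Hence $\sum\ord u_i\geq\nu$.

In case (B), goodness gives $\ord v_i\leq k/d$, so $\sum\ord u_i\leq2k/d<\nu$.
In case (C), it gives $\ord v_i\leq(k+1)\ell_i-1$. Since $\sum m_i\geq2$ or
$\sum m_i\ell_i<\ell$, we obtain $\sum\ord u_i\leq(k+1)\ell-2<\nu$. Both are
contradictions.

\medskip
In Steps 2 and 3 we take the product complex structure on $X$. Its spheres are
regular, and constant in the torus factor. We find a germ $f$, pulled back from
$\CP^k$, such that the triple is good and $\mathcal M(\ell,\nu)$ is regular and
nonempty.

\step{2}{Lines and conics}
In cases (A) and (B), let $f$ vary among the polynomial maps of degree at most
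$\nu$, in affine coordinates centered at $p$, that are submersions at $p$ with
$f(p)=0$. Simple spheres of degree $1$ or $2$ are embedded. For such a sphere,
the condition $\ord u\geq\nu'$ with $\nu'\leq\nu$ consists of $d(\nu'-1)$
independent linear conditions on $f$. By Sard's theorem, for almost every $f$
the triple is good and $\mathcal M(\ell,\nu)$ is regular. It is therefore
enough to find one $f$ with one regular solution, since that solution persists
for all nearby $f$.

Take a line or a smooth conic through $p$. Its normal bundle in $\CP^k$ is
$\bigoplus_{i=1}^{k-1}\mathcal O(e_i)$, where $(e_i)=(1,\dots,1)$ for the line
and $(e_i)=(4,2,\dots,2)$ for the conic. Choose local coordinates
$(t,\xi_1,\dots,\xi_{k-1})$ in which the curve is $\{\xi=0\}$ and the normal
sections vanishing at $p$ are the tuples $(tP_i(t))$ with $\deg P_i<e_i$.

We can split the indices $i$ into $d$ groups so that the $e_i$ in each group
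add up to $\nu-1$. For the conic this uses $\nu-1=2k/d\geq4$. Let $b_i$ be the
sum of the $e_{i'}$ that precede $e_i$ in its group. Let $f_a=\sum t^{b_i}\xi_i$,
the sum being over the $a$th group. Then $f$ is a submersion at $p$ and
vanishes on the curve. The linearized constraint is
\[
(P_i)\longmapsto\Big(\sum t^{b_i+1}P_i(t)\Big)_{a=1,\dots,d}
\in\big(t\,\C[t]/(t^\nu)\big)^d,
\]
which is an isomorphism. Replace $f$ by its Taylor polynomial of degree $\nu$.

\step{3}{Curves of arbitrary degree}
In case (C) we have $\nu+1=(k+1)\ell$. Since $k\geq2$, there are complex
numbers $\lambda_0,\dots,\lambda_k$ that span $\C$ over $\R$ and whose only
rational linear relation, up to a factor, is $\sum\lambda_i=0$. Let
$p=[1:\dots:1]$ and $f=\sum\lambda_i\log z_i$.

For a sphere $u=[u_0:\dots:u_k]$ of degree $\ell'$ through $p$, the form
$d(f\circ u)=\sum\lambda_i\,du_i/u_i$ is meromorphic on $\CP^1$. Its poles are
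simple, and they are exactly the zeros of the $u_i$, because the residue at
such a point is nonzero by the choice of the $\lambda_i$. So the form has at
most $(k+1)\ell'$ poles, and hence at most $(k+1)\ell'-2$ zeros. It follows
that $\ord u\leq(k+1)\ell'-1$, and the triple is good.

If $u\in\mathcal M(\ell,\nu)$, the same count shows that the zeros of the $u_i$
are $\nu+1$ distinct points. Write $u_i=\prod_{j=1}^\ell(1-x_{ij}t)$, so that
the $x_{ij}$ are distinct. The constraint reads
\[
\sum_{i,j}\lambda_i\,x_{ij}^{\,s}=0\qquad(1\leq s\leq\nu-1).
\]
Up to nonzero factors in its rows and columns, its Jacobian is a Vandermonde
matrix. So $u$ is regular.

To produce a solution we use a standard construction of flat surfaces; compare
\cite[Section 3.1]{GT}. Take $\ell$ copies of each vector $\lambda_i$ and order
them by argument. They form the sides of a convex polygon with nonempty
interior. On each side attach a half-infinite strip whose two infinite edges
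are glued together by translation, and compactify the resulting cylinder by a
point. All the vertices become a single point. The Euler characteristic is
$1-(\nu+1)+(\nu+2)=2$, so we obtain a Riemann sphere.

The form $dz$ has $\nu+1$ simple poles on this sphere. Their residues are the
$\lambda_i$, each $\ell$ times, up to a common factor. Its only zero is the
vertex, which therefore has order $\nu-1$. Put the vertex at $0$. Let $u_i$ be
the polynomial with $u_i(0)=1$ whose zeros are the poles belonging to
$\lambda_i$. Then $d(f\circ u)$ is a nonzero multiple of $dz$, so $\ord u=\nu$.
By the estimate in Step 1, $u$ is not a multiple cover. Thus
$u\in\mathcal M(\ell,\nu)$.

\step{4}{Conclusion}
Fix $0<c<c'<1$ and put $\varrho=(c'-c)/2$. Choose an integer $T$ with
$(T-1)\varrho^2>\ell R^2$. By assumption there is an embedding $\Psi$ into $X$
of the closure of $\B^{2d}(c')\times\B^{2(n-d)}(T+1)$. Let $J$ be generic among
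the tame structures that agree with $\Psi_*i$ on its image. Let $p=\Psi(0)$,
and let $f$ consist of the first $d$ coordinates of $\Psi^{-1}$.

Germs of complex charts in which the standard structure is tame form a
connected space. So this triple is connected to the triple of Step 2 or Step 3
by a generic path. By Step 1, the two signed counts of $\mathcal M(\ell,\nu)$
agree, and by Steps 2 and 3 they are positive. Hence there is a
$J$-holomorphic sphere $u$ of area $\ell R^2$ with $u(0)=p$ and
$\ord u\geq\nu$.

Let $\Sigma$ be the component containing $0$ of the preimage under $u$ of
$\Psi(\B^{2d}(c)\times\B^{2(n-d)}(T))$. On $\Sigma$ write
$\Psi^{-1}\circ u=(u',u'')$. Suppose that $|u''|$ takes all the values
$1,\dots,T-1$. Then $u$ passes through the centers of $T-1$ disjoint standard
balls of radius $\varrho$, and has area at least $\varrho^2$ in each of them.
This contradicts the choice of $T$.

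So $|u''|<T-1$ on $\Sigma$, and $u'\colon\Sigma\to\B^{2d}(c)$ is a proper
holomorphic map. It is not constant, since otherwise $\Sigma$ would be a closed
holomorphic curve in $\C^n$. It vanishes to order at least $\nu$ at $0$, so by
Lelong's inequality its area is at least $\nu c^2$. Therefore
$\ell R^2\geq\nu c^2$. Letting $c\to1$ proves the theorem. \qed

\end{document}
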